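\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thmIntro}{Theorem}
\newtheorem{corIntro}[thmIntro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sF}{{}^*\mathbb{F}}
\newcommand{\sZ}{{}^*\mathbb{Z}}
\newcommand{\sG}{{}^*\Gamma}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Fields and incidences in torsion-free hyperbolic groups}
\author{Claude}
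\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $r$-ary relation definable in a torsion-free hyperbolic group has the strong Erd\H{o}s--Hajnal property and satisfies a Zarankiewicz bound of the form $n^{r-1}(\log n)^C$. In particular, no formula reproduces in such a group the finite point-line configurations of an infinite field.
\end{abstract}

\section{Introduction}

Sela's proof that torsion-free hyperbolic groups are stable \cite{Sel8} opened these groups to the questions of geometric stability theory. One of the first, raised by Pillay, was whether an infinite field can be found in them. For free groups the answer is negative.

\begin{theorem}[Byron--Sklinos \cite{BS}, Sklinos \cite{Sk}]\label{Old}
No infinite field is definable, or even interpretable, in a non abelian free group.
\end{theorem}

The same statement for all torsion-free hyperbolic groups was conjectured in \cite{PPST}.

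An infinite field leaves a combinatorial trace: its plane contains $n$ points and $n$ lines with at least a constant times $n^{4/3}$ incidences, although two lines share at most one point. An upper bound for the number of edges of definable graphs without large complete bipartite subgraphs is therefore a quantitative form of the absence of fields. It is a much stronger statement. The random graph, for instance, interprets no infinite field but contains every finite configuration. Bounds close to linear are known for semilinear relations \cite{BCSTT}, for one-based theories \cite{CS2} and for $1$-semi-equational theories \cite{GMMTY}, and Walsberg \cite{Wa} showed that they exclude even local trace definitions of infinite fields. A second obstruction, which excludes fields of positive characteristic, is the strong Erd\H{o}s--Hajnal property \cite{CS1,To}.

We establish both properties, in every arity, for every torsion-free hyperbolic group. Throughout, $\Gamma$ is such a group. We assume that it is not cyclic; nothing is lost, as $\Z$ is definable in a free group. Let $\phi(\bar x_1,\ldots,\bar x_r)$, with $r\geq2$, be a formula over $\Gamma$, and let $A_i$ be a non-empty finite set of values for $\bar x_i$. A \emph{box} is a product $B_1\times\cdots\times B_r$ with $B_i\subseteq A_i$. It is \emph{homogeneous} if the truth value of $\phi$ is constant on it. The $i$-th \emph{face} of $a\in\prod A_i$ is the tuple $a_{\neq i}$ obtained by omitting $a_i$. Logarithms are in base $2$. Our main results are the following.

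\begin{thmIntro}\label{Lists}
There is $C=C(\Gamma,\phi)$ with the following property. If $n\geq4$ and $|A_i|\leq n$ for all $i$, then one can attach to each face a list of at most $(\log n)^C$ homogeneous boxes, so that every $a\in\prod A_i$ lies in a box that appears on the lists of all its $r$ faces.
\end{thmIntro}

\begin{thmIntro}\label{SEH}
There is $\delta=\delta(\Gamma,\phi)>0$ such that for all $A_1,\ldots,A_r$ some homogeneous box satisfies $|B_i|\geq\delta|A_i|$ for every $i$.
\end{thmIntro}

\begin{corIntro}\label{Zar}
In the setting of Theorem \ref{Lists}, suppose that there is no box with all sides of size $s$ on which $\phi$ holds identically. Then at most $rs\,n^{r-1}(\log n)^C$ elements of $\prod A_i$ satisfy $\phi$.
\end{corIntro}

The shape of this bound is optimal. The relation $x_1\cdots x_r=1$, on powers of a single element, requires the factor $n^{r-1}$. Proposition \ref{Sharp} shows that arbitrarily high powers of $\log n$ occur, already for $r=2$ and $s=3$ in a free group.

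\begin{corIntro}\label{Fields}
Let $\Gamma'$ be elementarily equivalent to $\Gamma$ and let $k$ be an infinite field. There is no formula $\phi(x,y)$ over $(\Gamma')^{eq}$ such that every finite set of points and lines of $k^2$ can be represented by values of $x$ and $y$, with $\phi$ expressing incidence. In particular $k$ is neither interpretable nor locally trace definable in $\Gamma'$.
\end{corIntro}

This contains Theorem \ref{Old} and the conjecture of \cite{PPST} mentioned above. Our constants come from compactness and are not explicit, and we do not treat groups with torsion.

The proof takes place in a nonstandard free group. We regard each $a_i$ as known to a different party, and we give the parties a small amount of common information. The words known to the parties then generate, together with certain centralizers, a subgroup that accounts for all long overlaps between its elements. We call such subgroups \emph{closed}. The central result, Theorem \ref{Descent}, allows us to deform any solution of a system of equations into a closed subgroup containing the coefficients. It follows that the truth of $\phi$ is decided by what each party can verify separately.

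We rely on the work of Sela and of Kharlampovich--Myasnikov on definable sets, and we pass from $\Gamma$ to a free group by the canonical representatives of Rips--Sela. Lemma \ref{Cover} is modelled on Sela's covering of rigid solutions by translates of the parameters \cite{Sel3}. The two devices in Lemma \ref{Finite} are borrowed from distance labellings of trees \cite{Pe} and from synchronizing sets for strings \cite{KK}.

Section \ref{Dio} collects what we need about Diophantine sets. Section \ref{Closed} is devoted to closed subgroups, and Section \ref{Sep} constructs them. In the last section we prove the results stated above.

\section{Some Diophantine geometry}\label{Dio}

The aim of this section is Proposition \ref{Orbit}, which lets us quantify a Diophantine condition over an orbit of automorphisms. We fix a finitely generated free group $\F$, a basis of $\F$, and an epimorphism $\pi:\F\to\Gamma$.

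\subsection{Diophantine formulas}

A \emph{Diophantine} formula is a positive existential formula with coefficients in $\Gamma$. It is equivalent to one of the form $\exists\bar z\,(V=1)$, see \cite[Section 2]{KM}.

\begin{fact}[{\cite[Sections 2 and 6]{KM}}]\label{QE}
Every formula over $\Gamma$ is equivalent to a boolean combination of formulas $\exists\bar x\,(U(\bar x,\bar p)=1\wedge\neg D(\bar x,\bar p))$, where $U=1$ is a finite system of equations and $D$ is Diophantine.
\end{fact}

\begin{fact}[Canonical representatives \cite{RS}]\label{Lift}
Let $U(\bar x)=1$ be a finite system over $\Gamma$. There are finitely many pairs $(s,\tilde U)$, where $s:\Gamma\to\F$ is a set-theoretic section of $\pi$ and $\tilde U(\bar x,\bar z)=1$ is a finite system over $\F$, such that:
\begin{itemize}
\item[(i)] if $\bar g$ solves $U$, then for one of the pairs $s(\bar g)$ extends to a solution of $\tilde U$ in $\F$;
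\item[(ii)] if $(\bar g,\bar z)$ solves one of the systems $\pi(\tilde U)$ in $\Gamma$, then $\bar g$ solves $U$.
\end{itemize}
\end{fact}

Here $\tilde U$ is obtained by triangulating $U$ and replacing each equation $x_1x_2x_3=1$ by the equations $x_i=z_ie_iz_{i+1}^{-1}$, $i\in\Z/3\Z$, for constants $e_i$ of bounded length with $\pi(e_1e_2e_3)=1$.

\begin{fact}[Equationality {\cite[Section 2]{Sel8}}]\label{Eq}
For every Diophantine $D(\bar x,\bar y)$ there is $N$ such that no sequence $(\bar p_i,\bar q_i)_{0\leq i\leq N}$ satisfies $D(\bar p_i,\bar q_j)$ for all $j<i$ and $\neg D(\bar p_i,\bar q_i)$ for all $i$. In particular, any intersection of instances of $D$ is a finite intersection, and so is Diophantine.
\end{fact}

The cited section treats free groups. The general case follows by Ramsey's theorem, since by Fact \ref{Lift} the relation $D(\bar x,\bar y)$ is a finite union of relations $\tilde D(s(\bar x),s(\bar y))$ with $\tilde D$ Diophantine over $\F$.

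\begin{lemma}\label{Exp}
For every Diophantine $D(t_1,\ldots,t_d,\bar y)$ there is $N$ such that, for all $\bar g,\bar q$ in $\Gamma$, if $D(g_1^{n_1},\ldots,g_d^{n_d},\bar q)$ holds whenever all $|n_i|\leq N$, then it holds for all $\bar n\in\Z^d$.
\end{lemma}
\begin{proof}
Treating one exponent at a time, we may assume $d=1$. Take $N$ from Fact \ref{Eq} for the formula $D(tu,\bar y)$, with variables split as $(t;u,\bar y)$. Suppose that $D(g^m,\bar q)$ fails with $|m|$ minimal, say $m>N$. Then $p_i=g^{m-i}$ and $\bar q_i=(g^i,\bar q)$ form a forbidden sequence.
\end{proof}

\subsection{Formal solutions}

Let $\Sigma$ be a compact connected surface with non-empty boundary and a marked point on each boundary component. We let $\tau$ range over the morphisms to $\Gamma$ from the fundamental groupoid of $\Sigma$ based at the marked points. Such a morphism is given by a finite tuple. We write $\partial\tau$ for its values on the boundary loops. The group $\Mod(\Sigma)$ of mapping classes fixing the boundary pointwise acts on these morphisms and preserves $\partial\tau$. We call $\tau$ \emph{non degenerate} if no entry of $\partial\tau$ is trivial and $\tau(\pi_1\Sigma)$ is non abelian. For a Diophantine $D(\tau,\bar q)$ put
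$$D^\forall(\tau,\bar q):=\forall\tau'\,\bigl(\partial\tau'=\partial\tau\to D(\tau',\bar q)\bigr).$$

\begin{fact}[Graded formal solutions {\cite[Theorem 3.7]{Sel2}, \cite[Section 2]{Sel7}}]\label{Formal}
Suppose that $\chi(\Sigma)\leq-2$ or that $\Sigma$ is a punctured torus. There is a Diophantine formula that implies $D^\forall(\tau,\bar q)$ and is equivalent to it when $\tau$ is non degenerate.
\end{fact}

This is Sela's theorem for the graded tower that consists of one surface flat over the parameters $(\tau,\bar q)$. The theorem provides finitely many graded closures, each carrying a formal solution, which cover every non degenerate fibre on which $D$ holds. As there are no abelian flats, each closure is the same surface flat over another finitely generated base. The Diophantine formula says that $(\tau,\bar q)$ extends to a morphism from one of these bases to $\Gamma$.

\begin{lemma}\label{Surface}
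For every $\Sigma$ and $D$ there is a Diophantine $D'$ such that $D^\forall(\tau,\bar q)$ implies $D'(\tau,\bar q)$, and $D'(\tau,\bar q)$ implies $D(\tau\alpha,\bar q)$ for all $\alpha\in\Mod(\Sigma)$.
\end{lemma}
\begin{proof}
We divide the morphisms $\tau$ into finitely many classes. For each class we give a Diophantine formula that always satisfies the second implication, and satisfies the first on that class. Their disjunction is $D'$.

Suppose that $\tau(\pi_1\Sigma)$ is abelian. For a morphism $\nu:H_1(\Sigma,\partial\Sigma)\to H_1(\Sigma)$ and a path $\gamma$ put $\tau_\nu(\gamma)=\tau(\nu[\gamma])\tau(\gamma)$, where $\nu[\gamma]$ is represented by a loop at the origin of $\gamma$. Then $\tau_\nu$ is a morphism with $\partial\tau_\nu=\partial\tau$. Every $\tau\alpha$ has this form, with $\nu[\gamma]=[\alpha(\gamma)\gamma^{-1}]$. By Lemma \ref{Exp} we may take the formula saying that the image is abelian and that $D(\tau_\nu,\bar q)$ holds for a suitable finite set of $\nu$.

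Now suppose that the image is non abelian, and let $I$ be the set of boundary components killed by $\tau$. Our formula includes the equations saying that these are killed. If $I$ is the whole boundary, $D^\forall$ becomes an intersection of instances of $D$, and Fact \ref{Eq} applies. Otherwise let $\bar\Sigma$ be obtained by capping the components in $I$. Then $\tau$ amounts to a non degenerate morphism $\bar\tau$ for $\bar\Sigma$ together with an arbitrary tuple $\bar u\in\Gamma^I$, and $\Mod(\Sigma)$ acts on $\bar\tau$ through $\Mod(\bar\Sigma)$. The formula $\forall\bar u\,D(\bar\tau,\bar u,\bar q)$ is Diophantine by Fact \ref{Eq}. We apply Fact \ref{Formal} to it, unless $\bar\Sigma$ is a pair of pants, a twice punctured projective plane or a punctured Klein bottle. In these three cases twists along disjoint curves generate a finite index subgroup of $\Mod(\bar\Sigma)$, and by Lemma \ref{Exp} a conjunction over finitely many mapping classes suffices.
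\end{proof}

\subsection{Limit groups}

All our limit groups are limit groups over free groups. They are finitely presented, and there is no infinite sequence of proper epimorphisms between them \cite{Sel1}. They are toral relatively hyperbolic \cite{Da}. We write $\Aut_P(L)$ for the group of automorphisms of $L$ fixing $P$ pointwise.

\begin{fact}[{\cite[Theorem 1.4 and its relative form in Section 4]{GL}}]\label{AutFact}
Let $L$ be a limit group, freely indecomposable relative to a finitely generated non abelian subgroup $P$. Then $\Aut_P(L)$ is a product of a finite set and of the following subgroups, associated with the abelian JSJ decomposition relative to $P$:
\begin{itemize}
\item the finitely generated abelian group of twists;
\item for each abelian vertex, the automorphisms of the vertex group fixing its peripheral subgroup;
\item for each surface vertex, the image of $\Mod(\Sigma)$.
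\end{itemize}
\end{fact}

\begin{proposition}\label{Orbit}
Let $L,P$ be as above and let $D\subseteq\Hom(L,\Gamma)$ be Diophantine. There is a Diophantine $D'\subseteq\Hom(L,\Gamma)$ such that:
\begin{itemize}
\item[(i)] if $k\in D'$, then $k\alpha\in D$ for all $\alpha\in\Aut_P(L)$;
\item[(ii)] if $k\notin D'$, then some morphism that agrees with $k$ on $P$ lies outside $D$.
\end{itemize}
\end{proposition}
\begin{proof}
The statement passes from two sets of automorphisms to their product, so we treat the factors in Fact \ref{AutFact} separately. For a finite set we take a finite conjunction. The group of twists, and the group attached to an abelian vertex, are each contained in a family $(\alpha_{\bar n})_{\bar n\in\Z^d}$ of endomorphisms fixing $P$, given by fixed words in the generators of $L$ and in powers $g_1^{n_1},\ldots,g_d^{n_d}$. By Lemma \ref{Exp}, the condition that $k\alpha_{\bar n}\in D$ for all $\bar n$ is Diophantine.

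For a surface vertex, realize $L$ by a graph of spaces containing $\Sigma$. Then $k$ determines a morphism $\tau$ for $\Sigma$. Replacing $\tau$ by any $\tau'$ with $\partial\tau'=\partial\tau$ gives a morphism $L\to\Gamma$ that agrees with $k$ on $P$, and $\tau'=\tau\alpha$ gives $k\alpha$. Apply Lemma \ref{Surface}.
\end{proof}

\section{Closed subgroups}\label{Closed}

Let $V$ be the structure of hereditarily finite sets, with names for $\F$, $\Gamma$, $\pi$ and the countably many sections provided by Fact \ref{Lift}. We work in a monster model ${}^*V$ of its theory. Since $V$ has a definable well-order, definably closed sets are elementary substructures. \emph{Internal} means definable with parameters in ${}^*V$, while \emph{finite} keeps its standard meaning. We write $x=O(y)$ if $|x|\leq my$ for some standard $m$, and $x=o(y)$ if $m|x|\leq y$ for all standard $m$. We write $x\asymp y$ if $x=O(y)$ and $y=O(x)$.

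The group $\sF$ is the vertex set of an internal tree. We denote length by $|g|$ and translation length by $\|g\|$. Finitely generated subgroups of $\sF$ are limit groups. A morphism from a limit group $L$ to $\sF$ is a tuple satisfying finitely many relations, so it can be precomposed with elements of ${}^*\Aut_P(L)$.

\begin{definition}
A subgroup $H$ with $\F\leq H\leq\sF$ is \emph{closed} if:
\begin{itemize}
\item[(C1)] the median of any three points of $H$ lies in $H$;
\item[(C2)] whenever $k,k'\in H$, $g\in\sF$, and $[1,k]\cap g[1,k']$ has length $\ell>0$ with $|k|+|k'|=O(\ell)$, we have $g\in H$;
\item[(C3)] for $k\in H$, every vertex of $[1,k]$ is at distance $o(|k|)$ from a point of $H$.
\end{itemize}
\end{definition}

The goal of this section is the following.

\begin{theorem}\label{Descent}
Let $H$ be closed and let $\F\leq P\leq H$ be finitely generated. Let $L\geq P$ be a limit group, freely indecomposable relative to $P$, and let $h:L\to\sF$ be the identity on $P$. Then for some $\alpha\in{}^*\Aut_P(L)$, either $h\alpha$ is not injective or $h\alpha(L)\leq H$.
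\end{theorem}

\subsection{Actions on trees}

The first fact is the shortening argument, that is, the statement that flexible quotients are proper. The second is Imanishi's theorem.

\begin{fact}[{\cite[Section 10]{Sel1}}]\label{Short}
Let $G$ be a limit group, freely indecomposable relative to a finitely generated non abelian subgroup $S$. Let $\F'$ be free of finite rank and let $f:G\to{}^*\F'$ send the generators of $S$ to elements of length at most $\lambda$. Then for some $\sigma\in{}^*\Aut_S(G)$, either $f\sigma$ is not injective or $|f\sigma(g)|=O(\lambda)$ for all $g\in G$.
\end{fact}

\begin{fact}[{\cite[Theorem 3.1]{GLP}}]\label{Imanishi}
Let $I$ be a finite disjoint union of compact real intervals, equipped with finitely many isometries between open subintervals. After removing a finite set, $I$ is a disjoint union of finitely many invariant \emph{components}, each a finite union of open intervals. In each component, either all orbits are dense, or compositions of the isometries map each interval onto each other one.
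\end{fact}

The next lemma is a form of Abhyankar's inequality.

\begin{lemma}\label{Scales}
Suppose that $q_1,\ldots,q_j$ lie in an $m$-generated subgroup of $\sF$, that all $\|q_i\|$ are infinite, and that $\|q_{i+1}\|=o(\|q_i\|)$. Then $j\leq4m$.
\end{lemma}
\begin{proof}
Embed $\F$ in $SL_2(\Z)$ as a Schottky group, so that $\log|\mathrm{tr}\,g|\asymp\|g\|$ for $g\neq1$. Each $|\mathrm{tr}\,q_i|$ is infinite and exceeds all standard powers of the next one. Hence these traces are algebraically independent. They lie in a field generated by $4m$ elements.
\end{proof}

Let $H$ be closed. For a convex subgroup $\Lambda\neq0$ of $\sZ$, put $\F_\Lambda=\{g:|g|\in\Lambda\}$ and $H[\Lambda]=\langle H,\F_\Lambda\rangle$.

\begin{lemma}\label{Amalgam}
The natural map $H*_{H\cap\F_\Lambda}\F_\Lambda\to H[\Lambda]$ is an isomorphism.
\end{lemma}
\begin{proof}
Otherwise take a non trivial element of the kernel with the fewest syllables. Up to conjugation it is $k_1s_1\cdots k_ms_m$, where $k_i\in H\setminus\F_\Lambda$, $s_i\in\F_\Lambda\setminus H$ and $|k_1|$ is maximal. It labels a closed path in a tree, so $[1,k_1]$ is covered by the other segments of the path. Since $|s_i|=o(|k_1|)$, the segment labelled by some $k_i$ with $i>1$ covers a length at least $|k_1|/2m$. By (C2), the product $g=k_1s_1\cdots k_{i-1}s_{i-1}$, computed in $\sF$, lies in $H$. Then $(g^{-1}k_1)s_1\cdots k_{i-1}s_{i-1}$ is a non trivial element of the kernel with fewer syllables.
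\end{proof}

\begin{lemma}\label{Gauge}
Let $Y$ be a non-empty finite subset of $(H\cap\F_\Lambda)\setminus\{1\}$, and let $q\in Y\cup Y^2$ have maximal translation length. There is $k\in H\cap\F_\Lambda$ with $|k^{-1}yk|\leq2\|q\|$ for all $y\in Y$.
\end{lemma}
\begin{proof}
The projection $k_y$ of $1$ to the axis of $y$ is the median of $1,y,y^{-1}$, so it lies in $H\cap\F_\Lambda$. Let $k=k_{y_0}$ be the projection farthest from $1$. If the axes of $y$ and $y_0$ meet, the segment from $1$ to a common point passes through $k_y$ and then $k$, so $k$ is on the axis of $y$. If they are disjoint, the bridge between them starts at $k$, for otherwise $|k_y|>|k|$. The bridge has length at most $\|yy_0\|/2$. In both cases $|k^{-1}yk|\leq\|y\|+\|yy_0\|$.
\end{proof}

\subsection{Labelled complexes}

For the rest of the section we keep the hypotheses of Theorem \ref{Descent}. We put $\mathcal O=h\circ{}^*\Aut_P(L)$ and assume, as we may, that every member of $\mathcal O$ is injective.

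We consider finite connected $2$-complexes $\cX=\cY\cup\cZ$, where $\cY,\cZ$ are subcomplexes, with a base vertex $o\in\cY$. We require that $\pi_1(\cX,o)=L$ and that $P$ be represented by loops in $\cY$. A \emph{labelling} assigns to each oriented edge an element of $\sF$, with inverse labels on opposite edges and trivial product around each $2$-cell. It induces a morphism $L\to\sF$, and it is \emph{admissible} if this morphism lies in $\mathcal O$. In the next two lemmas $z$ is an admissible labelling, and $\mu$ is the largest length of a label on $\cY\cap\cZ$, or $0$ if there is none.

\begin{lemma}\label{Relabel}
Some admissible labelling agrees with $z$ on $\cY$ and has labels of length $O(1+\mu)$ on $\cZ$.
\end{lemma}
\begin{proof}
Let $L^+$ be generated by the edges of $\cX$ and two extra letters, with the $2$-cells as relators. Then $L^+=L*T$, where $T$ is free on the extra letters and on one path from $o$ to each vertex $v\neq o$. Let $\F^+$ be the free product of $\F$ with the free group on the extra letters and on new letters $t_v$, $v\neq o$. Put $t_o=1$. Define $f:L^+\to{}^*\F^+$ to fix the extra letters and to send an edge $e$ from $v$ to $w$ to $t_v^{-1}z(e)t_w$. Then $f|_L\in\mathcal O$.

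Let $B$, $G$, $S$ be generated by the extra letters together with the edges of $\cY$, $\cZ$, $\cY\cap\cZ$ respectively. Then $L^+=B*_SG$ and $P\leq B$. Write $G=G_1*G_2$, with $G_1$ freely indecomposable relative to $S\leq G_1$. Since $L$ is the smallest free factor of $L^+$ containing $P$, it lies in $B*_SG_1$. Every $\sigma\in\Aut_S(G_1)$ extends to $L^+$ by the identity on $B$ and $G_2$, and for the same reason the extension preserves $L$.

We claim that $f\sigma$ is injective for every $\sigma\in{}^*\Aut_S(G_1)$. Its restriction to $L$ lies in $\mathcal O$, so it is an injection into $\sF$. Moreover $f$ is internally onto. Hence the basis of $\F$ and the image under $f\sigma$ of the basis of $T$ internally generate ${}^*\F^+$. Their number is the rank of $\F^+$, so they form an internal basis, and the claim follows.

By Fact \ref{Short} we can choose $\sigma$ with $|f\sigma(g)|=O(1+\mu)$ for all $g\in G_1$. Let $\rho$ be the retraction of $L^+$ that kills $G_2$, and let $\kappa:{}^*\F^+\to\sF$ kill the added letters. The labelling $e\mapsto\kappa f\sigma\rho(e)$ is as required.
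\end{proof}

\begin{lemma}\label{Cover}
Suppose that $\cY\cap\cZ$ is a graph and $\mu$ is infinite. There is an admissible labelling that agrees with $z$ on $\cY$, in which every label on $\cZ$ is a finite product of subwords of labels on $\cY\cap\cZ$ and of elements of length $o(\mu)$.
\end{lemma}
\begin{proof}
Subdivide the $2$-cells of $\cZ$ into triangles. The admissible labellings that agree with $z$ on $\cY$ form an internal set, so we may assume that $z$ minimizes the total length of the labels on $\cZ$. By Lemma \ref{Relabel} this total is $O(\mu)$.

Each triangle maps to a tripod. Cone it off from a new vertex, labelling the new edges by the legs of the tripod. Every $2$-cell of $\cZ$ now reads $e=e'e''$ without cancellation. To each edge $e$ of $\cZ$ attach a real interval $I_e$ whose length is the standard part of $|z(e)|/\mu$, and discard the intervals of length $0$. The $2$-cells give isometric embeddings of $I_{e'}$ and $I_{e''}$ in $I_e$. We apply Fact \ref{Imanishi} to this system. Let $I_\partial$ be the union of the intervals attached to edges of $\cY\cap\cZ$.

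Let $U$ be a component that meets $I_\partial$. We claim that its closure is a finite union of intervals, each carried into $I_\partial$ by a composition of the isometries. This is clear unless the orbits in $U$ are dense. In that case, by compactness, it suffices to carry every one-sided germ of $U$ into $I_\partial$. For a germ at an interior point this follows from density. A germ at an endpoint of an interval of $U$ can be carried to a germ at an interior point. Indeed, otherwise its orbit would be a finite set of germs, and the points at a fixed small distance along them would form a finite orbit. This proves the claim.

Each of our isometries comes from an equality of subwords. So the lemma follows from the claim if every component meets $I_\partial$.

Suppose not, and let $W$ be the closure of the union of the components that miss $I_\partial$. Subdivide the edges of $\cZ$, without cancellation, at positions corresponding to the endpoints of $W$. Call the resulting edges that correspond to intervals of $W$ \emph{loose}. No edge of $\cY$ is subdivided or loose. In a cell $e=e'e''$, the invariance of $W$ shows that the loose edges occupy the same portions of the two sides, up to $o(\mu)$. For each maximal such portion, join its two initial vertices by a new edge, and likewise its two terminal vertices. The new edges have labels of length $o(\mu)$.

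Let $\cZ'$ be the subcomplex spanned by the loose edges and the $2$-cells that now contain them. Let $\cY'$ consist of all vertices and all other edges and cells. Then $\cY\subseteq\cY'$, and the edges of $\cY'\cap\cZ'$ are the new edges. By Lemma \ref{Relabel} we can give the loose edges labels of length $o(\mu)$ without changing any other label. On the triangulated complex we started with, this decreases the total length by an amount $\asymp\mu$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{Descent}}

A \emph{stage of height $j$} consists of $g\in\mathcal O$, a convex subgroup $\Lambda\neq0$ and elements $q_1,\ldots,q_j\in L$ such that:
\begin{itemize}
\item $g(L)\leq H[\Lambda]$, and each $g(q_i)$ is conjugate in $H[\Lambda]$ to an element of $H$;
\item $\|g(q_i)\|\notin\Lambda$ for all $i$, and $\|g(q_{i+1})\|=o(\|g(q_i)\|)$ for $i<j$.
\end{itemize}
Taking $\Lambda=\sZ$ gives a stage of height $0$, and by Lemma \ref{Scales} the heights are bounded. Fix a stage of maximal height $j$.

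Take the complex of a finite presentation of $L$ whose generators include generators of $P$, and label it by $g$. For each $i$ attach an edge leading to a new vertex, a loop at that vertex and a $2$-cell, expressing that $g(q_i)$ is conjugate in $H[\Lambda]$ to an element of $H$. This does not change the fundamental group. Subdivide the edges whose labels are not in $H$, so that every label lies in $H$ or in $\F_\Lambda$.

Suppose that a $2$-cell has a label outside $H$ and a label outside $\F_\Lambda$. By Lemma \ref{Amalgam} and normal forms, its boundary has a subpath whose labels all lie in one factor, not all in both, and whose product lies in $H\cap\F_\Lambda$. Cut this subpath off by a new edge. After finitely many such steps, each $2$-cell has all its labels in a single factor.

Let $\cY$ consist of all vertices and of the edges and $2$-cells labelled in $H$. Let $\cZ$ consist of all vertices, the edges labelled in $\F_\Lambda$, and the remaining $2$-cells. Finally add to $\cY$ a new base vertex, joined to the old one by an edge labelled $1$.

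Given $k_v\in H\cap\F_\Lambda$, with $k_v=1$ at the new base vertex, we may replace the label $z(e)$ of each edge from $v$ to $w$ by $k_v^{-1}z(e)k_w$. This preserves the induced morphism, and it keeps the labels of $\cY$ in $H$ and those of $\cZ$ in $\F_\Lambda$. In each component of the graph $\cY\cap\cZ$, we first make the labels on a maximal tree trivial in this way, and then apply Lemma \ref{Gauge} to the remaining non trivial labels. Let $\mu\in\Lambda$ be the largest length of a label on $\cY\cap\cZ$ afterwards. Unless $\mu=0$, some loop $q_{j+1}$ in $\cY\cap\cZ$ has a label of translation length $\asymp\mu$.

Suppose that $\mu$ is infinite, and let $\Lambda'=\{x:x=o(\mu)\}$. By Lemma \ref{Cover} and (C3), some admissible labelling is unchanged on $\cY$ and takes values in $H[\Lambda']$. The conjugacy classes of $q_1,\ldots,q_{j+1}$ are represented by loops in $\cY$. Hence their images are conjugate in $H[\Lambda']$ into $H$, and their translation lengths are unchanged. This is a stage of height $j+1$, a contradiction.

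So $\mu$ is finite. Lemma \ref{Relabel} gives an admissible labelling with labels in $H$ on $\cY$ and in $\F$ on $\cZ$. The induced morphism has image in $H$. \qed

\section{Separated systems}\label{Sep}

In this section we describe the common information that the parties need, and we show that it decides all formulas. Let $M_0,M_1,\ldots,M_r$ be small elementary substructures of ${}^*V$ with $M_0\subseteq M_i$. Put $G_i=\sF\cap M_i$ and $E_i=\sZ\cap M_i$.

\begin{definition}
The system $(M_i)$ is \emph{separated} if every real number is the standard part of a rational in $M_0$, and the following hold for all distinct $i,j\geq1$:
\begin{itemize}
\item[(S1)] every segment from a point of $G_i$ to a point of $G_j$ contains a point of $G_0$;
\item[(S2)] if $W\in M_i$ and $W'\in M_j$ are non-empty hyperfinite subsets of $\sF$ with $|W|\asymp|W'|$, then some set in $M_0$ meets each of them in a non-empty finite set;
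\item[(S3)] if $n_1\in E_1,\ldots,n_r\in E_r$ have positive sum, then there are $m_1\leq n_1,\ldots,m_r\leq n_r$ in $E_0$ with positive sum.
\end{itemize}
\end{definition}

We fix a separated system. By (S1), $G_i\cap G_j=G_0$, and hence $E_i\cap E_j=E_0$. Applying (S3) to $n_1+1,n_2,\ldots,n_r$ gives
\begin{equation}\label{Sum}
n_i\in E_i\text{ and }\textstyle\sum n_i=0\quad\Longrightarrow\quad n_1,\ldots,n_r\in E_0.
\end{equation}

We also fix automorphisms $\theta_1,\ldots,\theta_r$ of ${}^*V$ over $M_0$. The system $(\theta_iM_i)$ is again separated over $M_0$. For (S3) this is clear. For (S1), whether $c\in G_0$ lies on $[g,g']$ depends only on the first letters, if any, of $c^{-1}g$ and $c^{-1}g'$. For (S2), suppose that $|\theta_iW|\asymp|\theta_jW'|$. A power of $2$ of this order lies in $\theta_iE_i\cap\theta_jE_j=E_0$. So $|W|\asymp|W'|$, and the same set works for both pairs.

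\subsection{Normal forms}

Call $c\in\sF\setminus\{1\}$ \emph{basic} if, internally, it is cyclically reduced, not a proper power, and least among the cyclic permutations of $c^{\pm1}$. For basic $c$ put $Z_c=\{c^n:n\in\sZ\}$. The \emph{axis} of a coset $gZ_c$ is the axis of $gcg^{-1}$. We use three standard consequences of the Fine--Wilf theorem.
\begin{itemize}
\item[(P1)] If the axes of $gZ_c$ and $g'Z_{c'}$ share a segment of length $|c|+|c'|$, then $c=c'$ and the cosets coincide.
\item[(P2)] Let $0\leq i\leq r$. If a segment of length at least $2|c|$ with ends in $G_i$ lies on the axis of $gZ_c$, then $c\in G_i$ and $gZ_c$ meets $G_i$. Indeed, by (P1) the coset is definable from the segment.
\item[(P3)] The occurrences of a word $s$ in a word of length at most $2|s|$ form an arithmetic progression.
\end{itemize}

From now on we use only those $Z_c$ with $c$ basic in $\bigcup G_i$, unless stated otherwise. Let $K=\langle G_1,\ldots,G_r\rangle$, and let $H$ be generated by $K$ and these $Z_c$. Let $\hat H$ be the quotient of the free product of $G_1,\ldots,G_r$ and the $Z_c$ that identifies the copies of $G_0$ and, for $c\in G_i$, the two copies of $G_i\cap Z_c$. The natural map $\hat H\to H$ is injective on each factor. Statements about the position of elements of $\hat H$ refer to their images in the tree $\sF$.

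A \emph{frame} is a coset in $\hat H$ of some $G_i$ with $i\geq1$, called a \emph{block}, or of some $Z_c$, called a \emph{line}. The blocks $gG_i$ and $gG_j$ are \emph{adjacent} for $i\neq j$, and so are $gG_i$ and $gZ_c$ for $c\in G_i$. Any two frames are joined by a chain of adjacent frames. A chain is \emph{minimal} if it is as short as possible and, subject to this, contains as many lines as possible. Subchains of minimal chains are minimal.

\begin{lemma}\label{Chain}
Let $C_0,\ldots,C_m$ be a minimal chain and $J_i=C_{i-1}\cap C_i$. For all $q\in C_0$ and $q'\in C_m$ there are points $p_i\in J_i$ lying on $[q,q']$ in the order $p_1,\ldots,p_m$, possibly with repetitions.
\end{lemma}
\begin{proof}
Let $m=1$. For two blocks we use (S1). For $q\in G_i$ and $c\in G_i$, the first point of $Z_c$ on $[q,c^n]$ is within one period of the projection of $q$ to the axis, and so it lies in $G_i$.

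Let $m\geq2$. By induction it suffices to show that $J_1$ meets $[q,q']$. Suppose it does not. By the case $m=1$, neither does $J_2$. Choose $p_0\in J_1$, let $\beta$ be the median of $q,q',p_0$, and put $\sigma=(\beta,p_0]$. For $p\in J_1\cap\sigma$, the induction hypothesis applied to $p,q'$ gives a point of $J_2$ in $(\beta,p]$. For $p\in J_2\cap\sigma$, the case $m=1$ applied to $q,p$ gives a point of $J_1$ in $(\beta,p]$.

\smallskip\noindent
\textbf{Case 1: $J_1\cap\sigma$ has a point $p$ nearest to $\beta$.} Then $p\in J_2$, the set $J_1$ misses $[q,p)$, and $J_2$ misses $[q',p)$. If $C_0$ and $C_2$ are blocks, they share $p$, so they are equal or adjacent, against minimality. If $C_0$ is a line, its next point from $p$ towards $q$ belongs to $J_1$, which is impossible.

So $C_2$ is a line. Apply the induction hypothesis to $p,q'$. It gives $p_2=p$ and a point $p_3\in C_2$ on $[p,q']$, where we put $p_3=q'$ if $m=2$. If $p_3=p$, then $m\geq3$ and the blocks $C_1,C_3$ share a point, against minimality. Otherwise the next point of $C_2$ from $p$ towards $p_3$ belongs to $J_2$, which is impossible.

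\smallskip\noindent
\textbf{Case 2: there is no such point.} Then points of $J_1$ and $J_2$ strictly alternate infinitely often along $\sigma$. The frame $C_1$ is a block, since otherwise its first point on $[q,p_0]$ would put us in Case 1. All the points below lie in $C_1$, which embeds in $\sF$.

If $C_0$ and $C_2$ are lines, they coincide by (P1). If one of them is a line and the other a block, then the block meets $C_1$ in a coset of $G_0$, and (P2) for this coset shows that $C_0$ and $C_2$ are adjacent. Both conclusions contradict minimality.

So $J_1$ and $J_2$ are cosets of $G_0$. Take points $u,v,u',v',u''$ in this order, with $u,u',u''\in J_1$ and $v,v'\in J_2$. Translate so that $u'=1$. The word $s=v^{-1}v'$ lies in $G_0$. Let $Q$ be the set of initial points of those occurrences of $s$ along $[u,u'']$ that contain $1$. This set belongs to $M_0$ and contains $v$. By (P3), $v=v_0w^n$ with $v_0,w\in G_0$ and $n\in\sZ$. We have $v\neq v_0$, because the blocks $C_0,C_2$ are disjoint. Write $w=dc^ed^{-1}$ with $c,d\in G_0$ and $c$ basic. The line $v_0dZ_c$ contains $v_0d\in J_1$ and $vd\in J_2$. It can therefore replace the block $C_1$ in the chain, against minimality.
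\end{proof}

\begin{proposition}\label{IsClosed}
The map $\hat H\to H$ is an isomorphism, and $H$ is closed.
\end{proposition}
\begin{proof}
Call the elements of the $G_i$ and the $Z_c$ \emph{atoms}. Lemma \ref{Chain}, applied to $1$ and $g\in\hat H$, writes $g$ as a product of atoms whose images multiply without cancellation. This proves injectivity.

For (C1), let $\beta$ be the median of $1,u,v\in H$. By Lemma \ref{Chain} there are a frame with points $p\in[1,\beta]$, $q\in[\beta,u]$ and a frame with points $p'\in[1,\beta]$, $q'\in[\beta,v]$. Join them by a minimal chain. The lemma for $p,p'$ shows that every frame of the chain meets $[1,\beta]$. The lemma for $q,q'$ shows that one of them meets both $[\beta,u]$ and $[\beta,v]$. Frames are closed under medians, so this one contains $\beta$.

It suffices to prove (C2) and (C3) for atoms. For atoms in $G_i$, (C3) follows from the assumption on the rationals of $M_0$. The other atoms are $c^n$ with $n$ infinite, and then $|c|=o(|c^n|)$.

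For (C2), let $k,k'$ be atoms and let $I=[1,k]\cap g[1,k']$ have length $\ell$. If $\ell$ is finite then $g\in\F$, so assume that it is infinite. Suppose first that a subsegment of $I$ of length $\asymp\ell$ lies on the axis of a coset $Z=g_0Z_c$, where $c$ is any basic element with $|c|=o(\ell)$. Then $Z\subseteq H$: we use (P2) if $k\in G_i$, and (P1) if $k$ is an infinite power of a basic element. Similarly $Z\subseteq gH$, so $g\in H$.

Otherwise $k\in G_i$ and $k'\in G_j$ for some $i,j$, and no subword of $I$ of length $\asymp\ell$ has a period $o(\ell)$. Let $t$ be the power of $2$ with $\ell/8<t\leq\ell/4$. It lies in $M_i\cap M_j$. Choose a subsegment $I_0\subseteq I$ of length $2t$ with ends in $G_i$. Let $W\in M_i$ be the set of words of length $t$ read along $I_0$, and let $W'\in M_j$ be the set of those read along $[1,k']$ in either direction. Then $W\subseteq W'$.

A word in $W$ occurs only finitely often in $k^{\pm1}$ and $k'^{\pm1}$, since two occurrences at distance $o(\ell)$ would give it a period $o(\ell)$. Hence $|W|\asymp\ell\asymp|W'|$. Some $s\in W$ lies in $M_i\cap M_j$. This is clear if $i=j$. If $i\neq j$ it follows from (S2), because a finite set belonging to an elementary substructure is contained in it. The initial point of an occurrence of $s$ in $I_0$ now lies both in $G_i$ and in $gG_j$. So $g\in H$.
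\end{proof}

In what follows, $P$ is generated by $\F$ and finitely many elements of $\bigcup G_i$, and $L\geq P$ is a limit group. A \emph{$P$-morphism} is a morphism that is the identity on $P$.

\begin{lemma}\label{Specialize}
\begin{itemize}
\item[(i)] The restrictions $\theta_i|_{G_i}$ extend to a morphism $\theta:K\to\sF$.
\item[(ii)] Every $P$-morphism $L\to H$ belongs to a family $(h_{\bar n})_{\bar n\in\sZ^d}$ of $P$-morphisms $L\to H$, given by fixed words in elements of $K$ and in powers $c_1^{n_1},\ldots,c_d^{n_d}$ with $c_i\in K$. In particular $h_{\bar n}(L)\leq K$ for standard $\bar n$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $E_c$ be the sum of those $E_i$ for which $c\in G_i$. It is a pure subgroup of $\sZ$, since each $E_i$ is closed under division with remainder. Consider families of subgroups $E_c\leq R_c\leq\sZ$ with $\bigoplus_cR_c/E_c$ finitely generated. Define $\hat H(R)$ like $\hat H$, with $Z_c$ replaced by $\{c^n:n\in R_c\}$. Then $H\cong\hat H$ is the direct limit of these groups. By purity, $R_c$ is the direct sum of $E_c$ and a free abelian group, so $\hat H(R)$ retracts onto $\hat H(E)$. Hence $\hat H(E)$ embeds in $H$, and its image is $K$.

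For (i), we define $\theta$ on $\hat H(E)$ by sending $c^{\sum n_i}$ to $\prod\theta_i(c^{n_i})$. If $c\notin G_0$ there is only one factor. If $c\in G_0$ the factors commute, and the product is well defined by (\ref{Sum}).

For (ii), as $L$ is finitely presented, the morphism lifts to some $\hat H(R)$, with each generator of $P$ going to its copy in $\hat H(E)$. Now send bases of the free abelian complements to arbitrary elements $n_1,\ldots,n_d$ of $\sZ$.
\end{proof}

\subsection{Transfer of formulas}

\begin{theorem}\label{Transfer}
Let $\bar a_i$ be a tuple from $\sG\cap M_i$, for $1\leq i\leq r$. Then $\bar a=(\bar a_1,\ldots,\bar a_r)$ and $\bar a'=(\theta_1\bar a_1,\ldots,\theta_r\bar a_r)$ satisfy the same formulas over $\Gamma$ in the group $\sG$.
\end{theorem}
\begin{proof}
We argue twice by induction on proper quotients of limit groups. Each time, a non injective morphism $h:L\to\sF$ is handled by the induction hypothesis for $h(L)$.

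\smallskip\noindent
\textbf{Step 1.} \emph{If there is a $P$-morphism $h:L\to\sF$, then there is one with image in $K$.}

If $L$ splits freely relative to $P$, we precompose $h$ with the retraction to the factor containing $P$ and use induction. Otherwise, by Theorem \ref{Descent} and Proposition \ref{IsClosed}, we may assume that $h$ is not injective or that $h(L)\leq H$. In the latter case we use Lemma \ref{Specialize}(ii).

\smallskip\noindent
\textbf{Step 2.} \emph{The theorem holds for Diophantine formulas.}

Suppose that $U(\bar x,\bar a)=1$ in $\sG$. Lift this solution by Fact \ref{Lift}, and note that $s(\bar a_i)$ lies in $G_i$. By Step 1, the system $\tilde U$ has a solution in $K$ extending $s(\bar a)$. Applying $\pi\theta$ gives a solution of $U(\bar x,\bar a')=1$. The converse follows by symmetry, since $(\theta_iM_i)$ is separated.

\smallskip\noindent
\textbf{Step 3.} \emph{Let $h:L\to\sF$ be a $P$-morphism and let $D$ be a Diophantine condition on $\Hom(L,\Gamma)$ with $\pi h\notin D$. Then some $k:L\to\sG$ satisfies $k|_P=\pi\theta|_P$ and $k\notin D$.}

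Suppose first that $h(L)\leq H$. By Lemmas \ref{Specialize}(ii) and \ref{Exp} we may assume that $h(L)\leq K$. Then $k=\pi\theta h$ works, by Step 2 applied to the images under $\pi$ of the finitely many elements of $\bigcup G_i$ involved.

Suppose next that $L=L_1*L_2$ with $P\leq L_1$ and $L_2\neq1$. Write morphisms on $L$ as pairs. By Fact \ref{Eq}, the intersection of the sets $\{k_1:(k_1,\pi u)\in D\}$ over all $u\in\Hom(L_2,\F)$ is a finite intersection. Hence $(\pi h|_{L_1},\pi u)\notin D$ for some standard $u$. The morphism $(h|_{L_1},u)$ is not injective, as $u(L_2)\leq\F\leq P$, and we use induction.

In the remaining case take $\alpha$ from Theorem \ref{Descent} and $D'$ from Proposition \ref{Orbit}. By part (i) of that proposition, $\pi h\alpha\notin D'$. By induction or by the first case, some $k\notin D'$ extends $\pi\theta|_P$. Part (ii) completes the step.

\smallskip
Now suppose that $U(\bar x,\bar a)=1\wedge\neg D(\bar x,\bar a)$. Lift $(\bar x,\bar a)$ to a solution of some $\tilde U$. Let $L\leq\sF$ be generated by $\F$ and this solution, and let $P=\langle\F,s(\bar a)\rangle$. Step 3 and Fact \ref{Lift}(ii) give $\bar x'$ with $U(\bar x',\bar a')=1\wedge\neg D(\bar x',\bar a')$. We conclude by symmetry and Fact \ref{QE}.
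\end{proof}

\begin{corollary}\label{Box}
Let $A_1,\ldots,A_r\in M_0$ be hyperfinite sets of tuples from $\sG$, and let $a_i\in A_i\cap M_i$. Then $(a_1,\ldots,a_r)$ lies in a homogeneous box that belongs to $M_0$.
\end{corollary}
\begin{proof}
Since the $\theta_i$ were arbitrary, the separate types of the $a_i$ over $M_0$ in ${}^*V$ together decide $\phi$. Apply compactness.
\end{proof}

\section{Main proof}

It remains to produce separated systems with little common information. We do this twice: for every tuple, which gives Theorem \ref{Lists}, and for a random tuple, which gives Theorem \ref{SEH}. The corollaries and the lower bound are proved in the last subsection.

\subsection{Common information}

\begin{lemma}\label{Finite}
Let $c,d,t$ be positive integers.
\begin{itemize}
\item[(i)] Let a finitely supported probability measure on $\F$ be given. One can attach to each $u\in\F$ a list of at most $d$ points, using at most $d2^d$ points altogether, with the following property. For each $u$, the set of $u'$ such that no point of $[u,u']$ is on both lists has measure at most $2^{-d}$.
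\item[(ii)] Let a finitely supported probability measure be given on pairs $(W,W')$ of subsets of $\F$ with sizes in $[t/c,ct]$. There are $d$ finite sets such that, for all pairs outside a set of measure at most $2^{-d}$, one of them meets each of $W,W'$ in at least one and at most $30c^2$ points.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Every subtree of positive measure has a vertex whose removal leaves components of at most half that measure. In each round, remove such a vertex from every component of measure greater than $2^{-d}$, and put it on the lists of all vertices of that component. There are at most $d$ rounds, each removing at most $2^d$ vertices. The first vertex removed from $[u,u']$ is on both lists. If none is removed, then $u'$ lies in the final component of $u$.

(ii) Select each relevant element independently with probability $\min(1,3c/t)$. The resulting set misses $W$ with probability at most $e^{-3}$. By Markov's inequality it meets $W$ in more than $30c^2$ points with probability at most $1/10$. So it suits a given pair with probability at least $1/2$. Take $d$ independent samples.
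\end{proof}

In both proofs we take an ultrapower $\mathcal V\prec{}^*V$ of $V$ along a sequence of counterexamples. It is $\aleph_1$-saturated and contains hyperfinite sets $A_1,\ldots,A_r$. We choose an infinite integer $\omega\in\mathcal V$, and an initial segment $J$ of the natural numbers of $\mathcal V$ that contains $\omega$ and is closed under multiplication. Put
$$\cl(X)=\mathrm{dcl}(X,A_1,\ldots,A_r,J).$$
For a finite tuple $x$, every element of $\cl(x)$ has the form $f(x,j)$, where $j\in J$ and $f$ is one of the countably many functions definable over $A_1,\ldots,A_r,\omega$. By saturation, the fractions $j/\omega\in\cl(\emptyset)$ and their negatives have all real numbers as standard parts. Whenever we apply Lemma \ref{Finite}, we make the least choice in the definable well-order.

For $a\in\prod A_i$ put $N_i=\cl(a_{\neq i})$. We will choose $M_0$ with $\cl(\emptyset)\subseteq M_0\subseteq\bigcap N_i$, and put $M_i=\cl(M_0,a_i)$. Then $M_j\subseteq N_i$ for $j\neq i$. To show that the system is separated, it suffices to verify (S1) and (S2) for each pair $(M_i,N_i)$. Indeed, if $\sum n_i\geq1$, then (S1) for powers of a basis element gives $m_1\in E_0$ with $1-\sum_{i>1}n_i\leq m_1\leq n_1$. Replacing the $n_i$ one after another in this way yields (S3).

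\subsection{Arbitrary tuples}

\begin{proof}[Proof of Theorem \ref{Lists}]
Take counterexamples for $C=1,2,\ldots$. Lists of length $n$ always suffice, so $n$ is infinite in the ultrapower. Let $\omega=\lceil\log n\rceil$, and let $J$ consist of the integers bounded by a standard power of $\omega$. Let $a\in\prod A_i$ be any tuple in $\mathcal V$, and put $M_0=\bigcap N_i$. Then $M_i\cap N_i=M_0$.

Let $u=f(a,j)$ and $u'=f'(a,j')$ be elements of $\sF$, with $j,j'\leq\omega^c$. As the tuple and the indices vary, $f$ and $f'$ take fewer than $2^{\omega^2}$ values. Apply Lemma \ref{Finite}(i) with $d=\omega^2$ to the uniform measure on those values that lie in $\sF$. No value is exceptional, so some point of $[u,u']$ is on both lists. Since $d\in J$, this point lies in $\cl(u)\cap\cl(u')$. For $u\in M_i$ and $u'\in N_i$ it lies in $M_0$, which proves (S1).

Let $W=f(a,j)\in M_i$ and $W'=f'(a,j')\in N_i$ be as in (S2). A power $t$ of $2$ with $t\asymp|W|\asymp|W'|$ lies in $M_i\cap N_i=M_0$. Enlarge $c$ so that both sizes lie in $[t/c,ct]$. Apply Lemma \ref{Finite}(ii), with $d=\omega^2$, to the uniform measure on all pairs of values of $f,f'$ with sizes in this range. Again there are no exceptions, and the $d$ sets lie in $\cl(t)\subseteq M_0$. This proves (S2).

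By Corollary \ref{Box}, $a$ lies in a homogeneous box that, for each $i$, has the form $f_i(a_{\neq i},j_i)$ with $j_i\leq\omega^c$. By $\aleph_1$-saturation, finitely many functions and a single standard $c$ suffice for all $a$. Attach to each face those values of these functions that are homogeneous boxes. The lists have length bounded by a standard power of $\log n$, contrary to the choice of the counterexamples.
\end{proof}

\subsection{Random tuples}

\begin{proof}[Proof of Theorem \ref{SEH}]
Give $\prod A_i$ the uniform measure. If the theorem fails, then in a suitable ultrapower the largest measure $\delta$ of a homogeneous box is infinitesimal. Choose an infinite $\omega$ with $\delta<2^{-\omega^2}$, and let $J$ consist of the integers bounded by a standard power of $2^\omega$. Put $M_0=\cl(\emptyset)$.

Fix $i$, functions $f,f'$ and a standard $c\geq2$. Let $j,j'$ range below $2^{c\omega}$, and put $d=3c\omega$. We exclude three sets of tuples $a$.

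First, when $f,f'$ take values in $\sF$, apply Lemma \ref{Finite}(i) to the distribution of $f'(a_{\neq i},j')$. All listed points lie in $M_0$, since $d2^d\in J$. Exclude $a$ if, for some $j,j'$, no listed point lies between $f(a_i,j)$ and $f'(a_{\neq i},j')$. As $a_i$ and $a_{\neq i}$ are independent, this set has measure at most $2^{2c\omega-d}$.

Second, when $f,f'$ take hyperfinite subsets of $\sF$ as values, consider the random pair $W=f(a_i,j)$, $W'=f'(a_{\neq i},j')$. For each power $t$ of $2$, condition on the event that $t\leq|W|<2t$ and $t/c\leq|W'|\leq ct$, and apply Lemma \ref{Finite}(ii). Exclude $a$ if some $j,j'$ give an exceptional pair. The events are disjoint, so this set also has measure at most $2^{2c\omega-d}$.

Third, exclude the homogeneous boxes of the form $f(j)$. Their union has measure at most $2^{c\omega}\delta$.

Altogether we have excluded countably many internal sets of infinitesimal measure. By saturation some $a$ avoids them all. For this $a$, the first exclusion gives (S1). In the situation of (S2), the relevant $t$ lies in $M_i\cap N_i$, hence in $M_0$ by (S1). So the second exclusion gives (S2). By Corollary \ref{Box}, $a$ lies in a homogeneous box belonging to $M_0$, contrary to the third exclusion.
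\end{proof}

\subsection{Incidences and fields}

\begin{proof}[Proof of Corollary \ref{Zar}]
Let $a$ satisfy $\phi$. Then $\phi$ holds on the whole box given for $a$ by Theorem \ref{Lists}, so some side $B_i$ has fewer than $s$ elements. The tuple $a$ is determined by $i$, the face $a_{\neq i}$, an entry of its list, and an element of $B_i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Fields}]
We may replace imaginaries by representatives, absorb the parameters into $x$, and add dummy variables to make the representations injective. Every finite pattern of $\phi$ in $\Gamma'$ then occurs in $\Gamma$. By Corollary \ref{Zar} with $r=s=2$, any $n$ points and $n$ lines of $k^2$ have at most $4n(\log n)^C$ incidences.

Now take the points of $X\times Y$ and the lines $y=ax+b$ with $(a,b)\in X\times Y$. In characteristic $0$, let $X=\{1,\ldots,m\}$ and $Y=\{1,\ldots,2m^2\}$. If $k$ is algebraic over a finite field, let $X=Y$ be a large finite subfield. Otherwise let $X$ and $Y$ consist of the polynomials over the prime field, in a fixed transcendental element, of degree less than $m$ and $2m$ respectively. In each case the number of incidences is at least a constant times $n^{4/3}$, where $n=|X||Y|$. This is a contradiction.
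\end{proof}

\begin{proposition}\label{Sharp}
For every $C$ there is a binary relation, definable in $\F$, which induces arbitrarily large $K_{3,3}$-free bipartite graphs with $n$ vertices and more than $n(\log n)^C$ edges.
\end{proposition}
\begin{proof}
Let $a,b$ be distinct basis elements, and let $\psi(x,y)$ say that $xy^{-1}$ is conjugate to $a^{\pm1}$. On the words $a^{\epsilon_1}b\cdots a^{\epsilon_d}b$ with $\epsilon\in\{0,1\}^d$, the formula $\psi$ defines the adjacency relation of the $d$-cube. Indeed, adjacent vertices clearly satisfy $\psi$, and the converse follows by abelianizing the normal closure of $a$ in $\langle a,b\rangle$.

Consider $\bigwedge_{i\leq m}\psi(x_i,y_i)$ on $m$-tuples of these words. This is a bipartite graph with $N=2^{dm}$ vertices on each side, regular of degree $\Delta=d^m$. A homomorphic image of $K_{3,3}$ in the cube is a star or a square, so there are $O(2^dd^3)$ such homomorphisms. Our graph therefore has $O(N\Delta^3)$ copies of $K_{3,3}$, with a constant depending on $m$.

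Keep each vertex independently with probability $p=\eta\Delta^{-3/4}$, and then delete a vertex from each surviving copy. In expectation there are at most $2pN$ vertices and at least
$$p^2N\Delta-O(p^6N\Delta^4)=(1-O(\eta^4))\,p^2N\Delta$$
edges. For a small constant $\eta$, some outcome has average degree at least a constant times $p\Delta=\eta d^{m/4}$. Its number $n$ of vertices satisfies $\log n\leq dm+1$. Take $m>4C$ and let $d\to\infty$.
\end{proof}

\end{document}
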